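\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\L{\mathcal{L}}
\def\tr{\mathop{\rm tr}\nolimits}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\begin{document}

\title{Entire Hamiltonian stationary graphs \\ that are not special Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a negative answer, in every dimension $n\geq4$, to the Bernstein problem for the Hamiltonian stationary equation: there are entire solutions whose Lagrangian phase is not constant. The simplest one is a cubic polynomial on $\r^4$. The phase can be kept arbitrarily close to any subcritical value, so the threshold $(n-2)\pi/2$ in Warren's rigidity theorem cannot be lowered, and the graphs can be taken Hamiltonian stable. For $n=4,5$, every open interval of subcritical values is the range of the phase of an entire solution. The graphs are foliated by paraboloids of Lagrangian subspaces, and we determine the dimensions and phases for which such a construction is possible.
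\end{abstract}

\section{Introduction}

A Lagrangian submanifold of $\c^n$ is {\em Hamiltonian stationary} if its volume is critical under compactly supported Hamiltonian deformations. These submanifolds were introduced by Y.G. Oh [O], and they are the regular critical points in the variational approach of R. Schoen and J. Wolfson [SW] to special Lagrangian geometry. For the graph of the gradient of a function $u$, the condition is the fourth order equation
\begin{equation}\label{HS}
\Delta_g\theta=0,\qquad \theta=\tr\arctan D^2u,\qquad g=I+(D^2u)^2 .
\end{equation}
The function $\theta$ is the {\em phase}, and the graph is special Lagrangian when $\theta$ is constant. A phase is called {\em subcritical} if $|\theta|<(n-2)\pi/2$.

The phase of a solution is a bounded harmonic function on the graph. This leads to the Bernstein problem for (\ref{HS}): {\em must a solution defined on all of $\r^n$ have constant phase?} M. Warren [W1] proved that it must if $u$ is semiconvex. Using the work of Y. Yuan [Y], he deduced that entire solutions with $\theta\geq(n-2)\pi/2+\delta$, $\delta>0$, are quadratic polynomials. Solutions with non-constant phase were found by J. Chen and M. Warren [CW] on exterior domains, and there are complete examples that are not graphs ([ACR], [LW]). Many non-quadratic entire solutions are known ([W2], [TTW], [L]), and recently a singular homogeneous one was found in dimension five ([BOS]), but all of these have constant phase. To our knowledge, no entire solution with non-constant phase was known in any dimension.

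In this paper we show that the answer is negative for every $n\geq4$. The simplest counterexample is
\begin{equation}\label{cubic}
u=\frac12\,x_4(x_1^2+x_2^2+x_3^2)-\frac16\,x_4^3,\qquad \theta=2\arctan x_4 .
\end{equation}
In Theorem 1 we construct, for $n=4,5$, an entire solution whose phase has as its range any prescribed open interval of subcritical values. In Theorem 2 we prove that these graphs are Hamiltonian stable when the interval is short. In Theorem 3 we obtain, for all $n\geq4$, stable counterexamples of at most cubic growth whose phase stays as close as we like to any subcritical value. Thus neither stability nor small oscillation of the phase restores the Bernstein property, and Warren's constant $(n-2)\pi/2$ is optimal even for the conclusion that the phase is constant.

The method comes from I. Castro, C.R. Montealegre and F. Urbano [CMU]. They produce minimal Lagrangian submanifolds of complex hyperbolic space by moving an umbilical hypersurface of a Lagrangian subspace along a curve, which is then determined by an ordinary differential equation with a first integral. We move in the same way the paraboloid $\xi\mapsto(\xi,|\xi|^2/2)$ that parameterizes their horospheres. Moving paraboloids in $\c^n$ were used by D. Joyce [J] for special Lagrangian submanifolds, in [JLT] for translating solitons, in [CL] for surfaces, and, in terms of the potential $u$, in [W2] and [TTW]. Our profile curves satisfy the same equation as those of the rotational examples in [ACR] and [CW]. The new point is global. For $n\geq4$, the special Lagrangian submanifolds swept out by round paraboloids lie over a slab. For $n=4,5$, letting the phase vary stretches the slab to the whole space while the phase remains bounded.

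In Theorem 4 we show that, among graphs foliated in this way, $n\geq4$ and a subcritical phase are necessary. Outside this class we make no claim for $n\leq3$, or for solutions with $\inf\theta=(n-2)\pi/2$.

\section{Preliminaries}

\subsection{Hamiltonian stationary graphs}

For a smooth function $u$ on $\r^n$, the graph $\Gamma_u=\{X+iDu(X)\,/\,X\in\r^n\}$ is a complete Lagrangian submanifold of $\c^n$ with induced metric $g=I+(D^2u)^2$. Diagonalizing $D^2u$ gives $|\theta|<n\pi/2$ and
\begin{equation}\label{alg}
\det(I+iD^2u)=e^{i\theta}\sqrt{\det g},\qquad g^{-1}=\Re\,(I+iD^2u)^{-1}.
\end{equation}
Let $\sigma$ be the second fundamental form and $J$ the complex structure. The cubic form $C(U,V,W)=\langle\sigma(U,V),JW\rangle$ is totally symmetric, and $\tr\sigma=J\nabla\theta$.

We will use the second variation formula of [O]. If $u$ solves (\ref{HS}), the second derivative of the volume along a compactly supported Hamiltonian deformation with initial normal velocity $J\nabla f$ is
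\begin{equation}\label{Q}
Q(f)=\int_{\Gamma_u}\Big((\Delta f)^2-2C(\nabla f,\nabla f,\nabla\theta)+\langle\nabla f,\nabla\theta\rangle^2\Big)dv .
\end{equation}
The graph is {\em Hamiltonian stable} if $Q(f)\geq0$ for every $f\in C_c^\infty(\Gamma_u)$.

\subsection{Graphs foliated by paraboloids}

From now on $m=n-1$ and $X=(x,s)\in\r^m\times\r$. A prime denotes $d/ds$. We consider smooth functions
\begin{equation}\label{ansatz}
u(x,s)=\frac12\,x^ta(s)x+b(s),
\end{equation}
where $a(s)$ is a symmetric matrix. For each $s$, the part of $\Gamma_u$ over $\r^m\times\{s\}$ is a paraboloid, possibly degenerate, in the affine Lagrangian subspace $(I+ia(s))\r^m\times(s+i\r)$. We put
\[
G=I+a^2,\qquad \chi=\arctan b''.
\]

\begin{proposition}
Let $u$ be given by (\ref{ansatz}).
\begin{description}
\item[a)] The phase depends only on $s$ if and only if
\begin{equation}\label{R1}
a''=2a'(a+b''I)G^{-1}a' .
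\end{equation}
In that case $\theta=\tr\arctan a+\chi$.
\item[b)] Assume (\ref{R1}). Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $G(0)^{-1}a'(0)$, and let $y=-2(b'-b'(0))$. Then $1+\lambda_jy>0$ for all $j$ and $s$, and the rank of $a'(s)$ is the number of non-zero $\lambda_j$. If
\[
\Pi=\prod_{j=1}^m(1+\lambda_jy),\qquad A=\sqrt\Pi\,\cos\chi,
\]
then
\begin{equation}\label{R2}
\theta'=\sum_{j=1}^m\frac{\lambda_j}{1+\lambda_jy}+\chi',\qquad
A'=\frac12A\theta'y',\qquad (y')^2=4\Big(\frac{\Pi}{A^2}-1\Big).
\end{equation}
Moreover, $u$ solves (\ref{HS}) if and only if $A\theta'$ is constant.
\end{description}
\end{proposition}

{\it Proof:\/} Let $Z=I+ia$, so that $Z^{-1}=(I-ia)G^{-1}$. We have
\[
I+iD^2u=\left(\begin{array}{c|c} Z & ia'x\\ \hline i(a'x)^t & 1+ib''+\frac i2x^ta''x\end{array}\right).
\]
The determinant is $S\det Z$, where the Schur complement $S$ is
\[
S=N+i\Big(b''+x^t\big(\tfrac12a''-a'aG^{-1}a'\big)x\Big),\qquad N=1+x^ta'G^{-1}a'x>0 .
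\]
Hence $\theta=\tr\arctan a+\arctan(\Im S/N)$. Indeed, this holds modulo $2\pi$ by (\ref{alg}), and exactly at $x=0$. The right side is independent of $x$ precisely when $\Im S=b''N$, which is (\ref{R1}). This proves a).

Now assume (\ref{R1}), so that $S=Ne^{i\chi}/\cos\chi$. The last column of $(I+iD^2u)^{-1}$ is $S^{-1}(-iZ^{-1}a'x,1)$. By (\ref{alg}),
\[
\sqrt{\det g}\;\nabla\theta=\theta'\,|\det Z|\,\big(-(\sin\chi\,I+\cos\chi\,a)G^{-1}a'x\,,\,\cos\chi\big).
\]
Put $T=\tr(G^{-1}a')$. We take the Euclidean divergence and use $(\log|\det Z|)'=\tr(aG^{-1}a')$. This gives
\begin{equation}\label{lap}
\sqrt{\det g}\;\Delta_g\theta=|\det Z|\,\big((\theta'\cos\chi)'-\theta'\,T\sin\chi\big).
\end{equation}

To compute $T$, choose a real matrix $Y(0)$ for which $Y^tGY=I$ and $Y^ta'Y={\rm diag}(\lambda_j)$ at $s=0$. Extend it by the linear equation
\[
Y'=-G^{-1}(a+b''I)a'Y .
\]
Then $Y(s)$ is invertible, and (\ref{R1}) yields $(Y^ta'Y)'=0$. Differentiating again gives $(Y^tGY)'=-2b''\,Y^ta'Y$. Therefore
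\[
Y^ta'Y={\rm diag}(\lambda_j),\qquad Y^tGY={\rm diag}(1+\lambda_jy).
\]
This proves the assertions about positivity and rank, and shows that $T=\sum_j\lambda_j/(1+\lambda_jy)$. The first identity in (\ref{R2}) follows from $(\tr\arctan a)'=T$, and the third from $y'=-2\tan\chi$. Since $(\log\sqrt\Pi)'=-T\tan\chi$, we get
\[
A'=-\sqrt\Pi\,\sin\chi\,(T+\chi')=\tfrac12A\theta'y',\qquad
(A\theta')'=\sqrt\Pi\,\big((\theta'\cos\chi)'-\theta'\,T\sin\chi\big).
\]
Comparison with (\ref{lap}) finishes the proof.$_{\diamondsuit}$

\section{Examples of entire solutions with symmetries}

\subsection{Examples invariant under $O(n-1)$}

For $m\in\{3,4\}$ and $0<c<m/2$, let
\[
F_c(\rho)=\frac{\rho^m}{(1+c(\rho-1))^2}-1,
\]
and let $\rho(s)$ be the solution to
\begin{equation}\label{ode}
\rho''=2\,\frac{dF_c}{d\rho}(\rho),\qquad\rho(0)=1,\quad\rho'(0)=0 .
\end{equation}

\begin{theorem}
Let $n\in\{4,5\}$ and $-(n-2)\pi/2\leq\theta_-<\theta_+\leq(n-2)\pi/2$. The solution to (\ref{ode}) is defined on $\r$, and there is a unique $c\in(0,m/2)$ for which
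\[
m\int_{-\infty}^{\infty}\frac{ds}{\rho(s)}=\pi+\theta_+-\theta_- .
\]
This $c$ tends to $0$ as $\theta_+-\theta_-\to0$. For this $c$, the function
\[
u(x,s)=\frac{|x|^2}{2}\tan\varphi(s)-\frac12\int_0^s\rho(t)\,dt,\qquad
\varphi(s)=\frac{\theta_--\pi/2}{m}+\int_{-\infty}^s\frac{dt}{\rho(t)},
\]
is a real analytic solution of (\ref{HS}) on $\r^n$. Its phase depends only on $s$ and increases strictly from $\theta_-$ to $\theta_+$. If $n=4$, then $u=O(|X|^3)$ at infinity.
\end{theorem}

{\it Proof:\/} We begin with equation (\ref{ode}). For $\rho\geq1$, the derivative of $F_c$ has the sign of
\[
\tfrac m2(1+c(\rho-1))-c\rho\;\geq\;\tfrac m2-c>0 .
\]
So $\rho(s)$ is even, strictly convex and at least $1$. Its energy integral is
\begin{equation}\label{energy}
(\rho')^2=4F_c(\rho).
\end{equation}
As $\rho\to\infty$ we have $F_c(\rho)\sim\rho^{m-2}/c^2$. Since $m\leq4$, the quotient $|\rho'|/\rho$ is bounded, and the solution exists on $\r$. Since $m\geq3$, we have $\rho'\to\pm\infty$ as $s\to\pm\infty$, and the integral
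\[
\Phi(c)=\int_{-\infty}^\infty\frac{ds}{\rho(s)}=\int_1^\infty\frac{d\rho}{\rho\sqrt{F_c(\rho)}}
\]
is finite.

For $\rho>1$, $F_c(\rho)$ is strictly decreasing in $c$. Hence $\Phi$ is strictly increasing, and it is continuous by dominated convergence. Also
\[
\lim_{c\to0}\Phi(c)=\int_1^\infty\frac{d\rho}{\rho\sqrt{\rho^m-1}}=\frac\pi m,\qquad\lim_{c\to m/2}\Phi(c)=\infty,
\]
the second limit because $F_{m/2}$ has a double zero at $\rho=1$. This proves the statements about $c$.

The function $\varphi$ increases strictly from $(\theta_--\pi/2)/m\geq-\pi/2$ to $(\theta_++\pi/2)/m\leq\pi/2$. So $|\varphi|<\pi/2$, and $u$ is real analytic on $\r^n$. It has the form (\ref{ansatz}), with $a=\tan\varphi\,I$ and $b'=-\rho/2$. As $\varphi'=1/\rho$, both sides of (\ref{R1}) equal
\[
\frac{2(\tan\varphi+b'')}{\rho^2\cos^2\varphi}\,I .
\]
Thus Proposition 1 applies, with $\lambda_j=1$, $y=\rho-1$ and $\Pi=\rho^m$. It gives
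\[
\theta=m\varphi+\chi,\qquad\tan\chi=-\rho'/2 .
\]
Comparing (\ref{energy}) with the third identity in (\ref{R2}), we find $A=1+c(\rho-1)$. The second identity then reads $c\rho'=\frac12A\theta'\rho'$. Since $\rho'$ vanishes only at $s=0$, we conclude that
\begin{equation}\label{flux}
A=\rho^{m/2}\cos\chi=1+c(\rho-1),\qquad A\theta'=2c .
\end{equation}
So $u$ solves (\ref{HS}) and $\theta'>0$. As $s\to\pm\infty$ we have $\chi\to\mp\pi/2$, and hence $\theta\to\theta_\pm$.

Finally let $n=4$. By (\ref{energy}), $\rho$ is comparable with $1+s^2$. Then $\pi/2-|\varphi|$ is bounded below by a positive multiple of $1/(1+|s|)$, so $\tan\varphi=O(|s|)$. Therefore $u=O(|X|^3)$.$_{\diamondsuit}$

\vspace{0.3cm}

For $c=1$ the solutions are elementary. If $n=4$, then $\rho=1+s^2$ and $\varphi=\arctan s$, and we obtain (\ref{cubic}) up to a linear term. This example can be checked directly. The eigenvalues of $D^2u$ are $s,s,|X|,-|X|$, so $\theta=2\arctan s$. The metric is
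\[
g=(1+s^2)|dx|^2+\langle x,dx\rangle^2+(1+|X|^2)\,ds^2 ,
\]
and so $\sqrt{\det g}\,\nabla\theta=2\,\partial_s$, which has zero divergence.

If $n=5$, then $\rho=\cosh2s$. Taking $\theta_\pm=\pm\pi/2$, we obtain
\[
u=\frac{|x|^2}{2}\tanh s-\frac14\sinh2s,\qquad\theta=2\arctan(\tanh s).
\]

\begin{remark}
{\rm The value $c=0$ gives special Lagrangian submanifolds of the type found in [J]. In that case $(\rho')^2=4(\rho^m-1)$, and for $m\geq3$ the solution blows up at a finite value of $s$. Any $c>0$ lowers the growth of the right side from $\rho^m$ to $\rho^{m-2}$. This is what makes the graph entire.}
\end{remark}

\subsection{Stability of the examples}

Unlike minimal graphs of codimension one, Hamiltonian stationary graphs do not come with a calibration, so their stability has to be proved.

\begin{theorem}
There exists $\varepsilon_0>0$ such that, if $\theta_+-\theta_-\leq\varepsilon_0$, the graph given by Theorem 1 satisfies
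\[
Q(f)\geq\frac12\int_{\Gamma_u}(\Delta f)^2dv
\]
for every $f\in C^\infty_c(\Gamma_u)$. In particular, it is Hamiltonian stable.
\end{theorem}

{\it Proof:\/} By Theorem 1 it suffices to prove the inequality for small $c$. We assume $c\leq1/8$. The letter $K$ denotes absolute constants.

\vspace{0.2cm}

{\it The metric.} Let $w=\sqrt\rho\,e^{i\varphi}$. The change of variable $x=(\Re w)\,\xi$ parameterizes $\Gamma_u$ by
\[
\Psi(s,\xi)=\Big(w(s)\,\xi\,,\,s+\frac i2\big(|\xi|^2-\rho(s)\big)\Big),\qquad\xi\in\r^m .
\]
We put $r=|\xi|$, $R=\rho+r^2$ and $p=\sqrt\rho\cos\chi$. We replace $s$ by the arc length $\tau$ of the curve $w$, which satisfies $ds=p\,d\tau$. Using $\varphi'=1/\rho$, $\rho'=-2\tan\chi$ and (\ref{flux}), we have
\[
\rho_\tau=-2\sqrt\rho\,\sin\chi,\qquad\varphi_\tau=\frac p\rho,\qquad
p=\frac{A}{\rho^{(m-1)/2}},\qquad\theta_\tau=\frac{2c}{\rho^{(m-1)/2}} .
\]
Since $A\leq\rho^{m/2}$, the function $q=p\,\theta_\tau$ satisfies $0<q\leq2c\leq1/4$.

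For a constant vector $v\in\r^m$,
\[
\Psi_\tau=e^{i\chi}\big(iw\xi/\sqrt\rho\,,\sqrt\rho\big),\qquad\Psi_v=\big(wv\,,i\langle\xi,v\rangle\big).
\]
These two vectors are orthogonal, and
\[
g=R\,(d\tau^2+dr^2)+\rho r^2g_S,
\]
where $g_S$ is the metric of the unit sphere $\s^{m-1}$. Hence $dv=R\,d\mu$ with $d\mu=\rho^{(m-1)/2}d\tau\,d\xi$, and $\Delta=R^{-1}\L$ with
\[
\L=\L_0+\rho^{-1}\Delta_S,\qquad
\L_0=\rho^{-(m-1)/2}\,\partial_\tau\big(\rho^{(m-1)/2}\partial_\tau\big)+\Delta_\xi .
\]
Here $\Delta_\xi$ is the Euclidean Laplacian and $\Delta_S$ is the Laplacian of $g_S$. Both $\L$ and $\L_0$ have smooth coefficients and are symmetric with respect to $d\mu$. They agree on functions of $(\tau,r)$. From $\rho^{(m-1)/2}\rho_\tau=-2\rho^{m/2}\sin\chi$ and $\chi_\tau=\theta_\tau-mp/\rho$ we obtain
\begin{equation}\label{LR}
\L\rho=2m-2q,\qquad\L R=4m-2q,\qquad\rho_\tau^2\leq4\rho,\qquad R_\tau^2+R_r^2\leq4R .
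\end{equation}

{\it The second variation.} The cubic form is the imaginary part of the Hermitian product of the second derivatives of $\Psi$ with its first derivatives. For $v_1,v_2\in\r^m$ we get
\[
C(v_1,v_2,\partial_\tau)=p\,\langle v_1,v_2\rangle,\qquad C(v_1,\partial_\tau,\partial_\tau)=0,
\]
\[
C(\partial_\tau,\partial_\tau,\partial_\tau)=R\chi_\tau+r^2\varphi_\tau=R\Big(\theta_\tau-(m-1)\frac p\rho\Big)-p .
\]
As $\nabla\theta=R^{-1}\theta_\tau\partial_\tau$, formula (\ref{Q}) becomes
\[
Q(f)=E(f)+\int Bf_\tau^2\,d\mu-2\int q\Big(\frac{f_r^2}{R^2}+\frac{|\nabla_Sf|^2}{\rho^2r^2}\Big)d\mu,
\]
where $\nabla_S$ is the gradient of $g_S$ and
\[
E(f)=\int\frac{(\L f)^2}{R}\,d\mu=\int(\Delta f)^2dv,\qquad
B=\frac{\theta_\tau}{R}\Big(2(m-1)\frac p\rho-\theta_\tau+\frac{2p}R\Big).
\]
Since $A\geq c\rho$, we have $2p/\rho\geq\theta_\tau$, so $B\geq0$. As $q\leq2c$, the theorem will follow from the inequality
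\begin{equation}\label{hardy}
\int\Big(\frac{f_r^2}{R^2}+\frac{|\nabla_Sf|^2}{\rho^2r^2}\Big)d\mu\leq K\,E(f).
\end{equation}
Both sides of (\ref{hardy}) split when $f$ is written as the sum of its mean over the spheres $r={\rm const}$ and the remainder. We treat the two parts separately.

\vspace{0.2cm}

{\it Functions with zero spherical mean.} Let
\[
\psi=\frac1{R\rho},\qquad h=\frac1\rho+\frac1{r^2}=\frac{R}{\rho r^2},\qquad
D(f)=\int\psi\,\big(f_\tau^2+f_r^2+h|\nabla_Sf|^2\big)\,d\mu .
\]
Since $\psi\geq R^{-2}$ and $\psi h=1/(\rho^2r^2)$, the left side of (\ref{hardy}) is at most $D(f)$. We use (\ref{LR}), $m\geq3$, $q\leq1/4$ and $1/R\leq h/4$ to find
\[
\frac{\L\psi}{\psi}\leq\frac{16-4m+2q}{R}+\frac{8-2m+2q}{\rho}\leq\frac9{2R}+\frac5{2\rho}\leq\frac{29}8\,h .
\]
The first non-zero eigenvalue of $\s^{m-1}$ is at least $2$, so $\int\psi hf^2d\mu\leq D(f)/2$. Integration by parts now gives
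\[
-\int\psi f\,\L f\,d\mu=D(f)-\frac12\int f^2\L\psi\,d\mu\geq\frac3{32}D(f).
\]
On the other hand $R\psi^2\leq\psi h$, so by the Cauchy--Schwarz inequality the left side is at most $(E(f)D(f)/2)^{1/2}$. Therefore $D(f)\leq KE(f)$.

\vspace{0.2cm}

{\it Functions of $(\tau,r)$.} Now $\L f=\L_0f$, and $\L_0$ commutes with the derivatives $\partial/\partial\xi_j$. Write $f_j=\partial f/\partial\xi_j$ and
\[
D_0(f)=\int\Big(\frac{|D^2_\xi f|^2}{R}+\frac{|D_\xi f|^2}{R^2}\Big)d\mu .
\]
By (\ref{LR}), $\L_0R^{-1}\leq(8-4m+2q)R^{-2}\leq-2R^{-2}$. Hence
\[
-\sum_j\int\frac{f_j\,\L_0f_j}{R}\,d\mu\geq\int\Big(\frac{|D^2_\xi f|^2}{R}-\frac12|D_\xi f|^2\L_0R^{-1}\Big)d\mu\geq D_0(f).
\]
Integrating by parts in $\xi_j$, the left side equals
\[
\int\frac{\L f}{R}\Big(\Delta_\xi f-\frac{2rf_r}{R}\Big)d\mu\leq K\big(E(f)D_0(f)\big)^{1/2},
\]
where we used $r^2\leq R$. So $D_0(f)\leq KE(f)$. This proves (\ref{hardy}) and the theorem.$_{\diamondsuit}$

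\section{More examples of entire solutions}

Taking products with Lagrangian subspaces extends the examples to all higher dimensions, and it allows us to reach every subcritical phase.

\begin{theorem}
Let $n\geq4$ and $|\theta_0|<(n-2)\pi/2$. For every sufficiently small $\varepsilon>0$ there is a real analytic solution $u$ of (\ref{HS}) on $\r^n$ such that:
\begin{description}
\item[a)] the range of the phase is exactly $(\theta_0-\varepsilon,\theta_0+\varepsilon)$;
\item[b)] $u=O(|X|^3)$ at infinity;
\item[c)] $\Gamma_u$ is Hamiltonian stable.
\end{description}
\end{theorem}

{\it Proof:\/} Write $\theta_0=\theta_1+(n-4)\alpha$ with $|\theta_1|<\pi$ and $|\alpha|<\pi/2$. Let $\varepsilon\leq\min\{\varepsilon_0/2,\pi-|\theta_1|\}$, and let $u_1$ be the solution on $\r^4$ given by Theorem 1 with $\theta_\pm=\theta_1\pm\varepsilon$. We define
\[
u(X_1,X_2)=u_1(X_1)+\tfrac12|X_2|^2\tan\alpha,\qquad(X_1,X_2)\in\r^4\times\r^{n-4}.
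\]
Then $\Gamma_u$ is the Riemannian product of $\Gamma_{u_1}$ and $e^{i\alpha}\r^{n-4}$. Its phase is that of $u_1$ plus $(n-4)\alpha$. So $u$ solves (\ref{HS}), and a) and b) hold.

Let subscripts $1$ and $2$ refer to the two factors. The last two terms in (\ref{Q}) involve only $\nabla_1f$, and
\[
\int(\Delta f)^2dv=\int\big((\Delta_1f)^2+2|\nabla_1\nabla_2f|^2+(\Delta_2f)^2\big)dv\geq\int(\Delta_1f)^2dv .
\]
Applying Theorem 2 on each slice $X_2={\rm const}$ proves c).$_{\diamondsuit}$

\begin{remark}
{\rm For $n\geq4$, consider the statement that every entire solution with $\theta>\Theta$ has constant phase. It is true for $\Theta>(n-2)\pi/2$ by [W1], and it is false for $\Theta<(n-2)\pi/2$ by Theorem 3.

The examples also limit the ways in which semiconvexity can be relaxed in [W1]. The polynomial (\ref{cubic}) satisfies $D^2u\geq-|X|\,I$. And if $\theta_-\geq\pi/2$ in Theorem 1, then $\varphi>0$, so $u$ is strictly convex on every hyperplane $s={\rm const}$.}
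\end{remark}

\section{A geometric characterization}

The graphs of Theorem 1 are foliated by paraboloids of Lagrangian subspaces, and the phase is constant on each leaf. The next result shows that the restrictions on the dimension and on the phase in that theorem are forced by this structure.

\begin{theorem}
Let $u$ be a solution of (\ref{HS}) on $\r^n$ of the form (\ref{ansatz}), whose phase is a non-constant function of $s$ alone.
\begin{description}
\item[a)] The matrix $a'(s)$ is semidefinite, of constant rank $3$ or $4$. In particular $n\geq4$.
\item[b)] The phase is subcritical at every point.
\item[c)] If $u$ is invariant under $O(n-1)$, then $n\in\{4,5\}$ and $u$ is one of the solutions in Theorem 1, up to sign, a translation in $s$, a rescaling $u\mapsto t^{-2}u(t\,\cdot)$ and the addition of an affine function.
\end{description}
\end{theorem}

{\it Proof of a):\/} We use the notation of Proposition 1. The constant $A\theta'=2c$ is not zero, and after changing the sign of $u$ we may assume $c>0$. By (\ref{R2}),
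\[
A=A(0)+cy .
\]
The phase is bounded, so
\begin{equation}\label{finite}
\int_{-\infty}^\infty\frac{ds}{A}<\infty .
\end{equation}
Thus $y$ is unbounded above on both half-lines. Since $1+\lambda_jy>0$, all the $\lambda_j$ are non-negative, and so $a'$ is semidefinite. Let $k$ be its rank.

For large $y$, the quotient $\Pi/A^2$ is comparable with $y^{k-2}$. If $k\leq2$, the last identity in (\ref{R2}) shows that $y'$ is bounded wherever $y$ is large. Then $A$ grows at most linearly, which contradicts (\ref{finite}). So $k\geq3$.

Consequently $|y'|$ is comparable with $y^{k/2-1}$ wherever $y$ is large, and in particular it does not vanish there. On each half-line, once $y$ has reached a large value it continues to increase with $|s|$. If $k\geq5$, it would become infinite at a finite value of $s$. Hence $k\in\{3,4\}$.

\vspace{0.2cm}

{\it Proof of b):\/} The same argument shows that $y'\to\pm\infty$, and so $\chi\to\mp\pi/2$, as $s\to\pm\infty$. The function $\theta=\tr\arctan a+\chi$ is strictly increasing, and $|\tr\arctan a|<m\pi/2$. Therefore $|\theta|<(m-1)\pi/2=(n-2)\pi/2$.

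\vspace{0.2cm}

{\it Proof of c):\/} Now $a=\tan\varphi\,I$ for some function $\varphi$ with $|\varphi|<\pi/2$. So $m=k\in\{3,4\}$, and the $\lambda_j$ are equal and positive. We translate $s$ so that $y$ attains its minimum at $0$, and we rescale so that $\lambda_j=1$. Put $\rho=1+y$. Then $\chi(0)=0$, $A=1+c(\rho-1)$ and $\varphi'=1/\rho$. By (\ref{R2}),
\[
\rho'=-2\tan\chi,\qquad\chi'=\frac{2c}{1+c(\rho-1)}-\frac m\rho .
\]
As $\rho''(0)=2(m-2c)\geq0$, we have $c\leq m/2$. Equality would make $\rho$ constant, which is impossible. So $0<c<m/2$. The solution of (\ref{ode}) satisfies the same system with the same initial data, and hence it coincides with $\rho$.

Let $\theta_\pm$ be the limits of $\theta=m\varphi+\chi$ as $s\to\pm\infty$. They lie in the range allowed in Theorem 1 by b), and $\varphi$ has the limits $(\theta_\pm\pm\pi/2)/m$. Thus $c$ and $\varphi$ are those of Theorem 1. Finally $b'+\rho/2$ is constant, so the two solutions differ by an affine function.$_{\diamondsuit}$

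\end{document}
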